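\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin={25mm,25mm}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\w{\wedge}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\ka{\kappa}

\begin{document}

\title[Entire solutions with two-sided quadratic growth]{Entire solutions of the special Lagrangian equation with two-sided quadratic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Special Lagrangian equation, Liouville theorem, subcritical phase}
\subjclass[2020]{35B53, 35J60, 53C38}

\begin{abstract}
We construct non-polynomial entire solutions of the special Lagrangian equation on $\R^n$ which are bounded above and below by positive multiples of $1+|x|^2$. They exist for all $n\geq 4$ and all phases in $(\pi/2,(n-2)\pi/2)$, and the upper end of this range is optimal. The ratio of the two bounds can be made to tend to $1$ as $n\to\infty$. These examples belong to a family of rotationally symmetric solutions with periodic Hessian, which exist at every subcritical phase.
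\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that an entire solution of the special Lagrangian equation which lies between two uniformly convex paraboloids need not be a quadratic polynomial. In high dimensions the two paraboloids can moreover be taken as close to each other as we like. We first review the equation and what is known about its entire solutions.

A function $u$ on a domain of $\R^n$ solves the special Lagrangian equation with phase $\Theta$ if the eigenvalues $\lambda_j$ of $D^2u$ satisfy
\begin{equation}\label{equ: slag}
\arctan\lambda_1+\cdots+\arctan\lambda_n=\Theta.
\end{equation}
Harvey-Lawson \cite{HL} showed that the graph $\{x+iDu(x)\}\subset\C^n$ is then calibrated, and hence volume minimising. The phase is called subcritical, critical or supercritical according to whether $|\Theta|$ is less than, equal to or greater than $(n-2)\pi/2$. The Liouville problem asks for conditions under which a smooth solution on $\R^n$ must be quadratic.

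Yuan proved that this is so if $u$ is convex \cite{Yuan02}, or if the phase is supercritical \cite{Yuan06}. At the critical phase there are non-polynomial entire solutions, due to Warren \cite{Warren} for $n=3$ and to Li \cite{Li} for $n\geq4$. However, the estimates of Warren-Yuan \cite{WarrenYuan} and Wang-Yuan \cite{WangYuan} imply that critical solutions with $|u|\leq C(1+|x|^2)$ are quadratic. Two recent works show that the subcritical case is different. Bhattacharya-Orriols-Skorobogatova \cite{BOS} found an odd, $2$-homogeneous solution on $\R^5$ with $\Theta=0$ which is $C^{1,1}$ but not $C^2$. Fan-Li-Wang \cite{FLW} disproved the interior gradient estimate by means of the functions
\begin{equation}\label{equ: FLW}
\frac{\tan\Theta}{2}(x_1^2+x_2^2)+\frac{\sec\Theta}{2}\,\mathrm{Re}\big(e^{2ikx_3}(x_1+ix_2)^2\big),\qquad|\Theta|<\frac{\pi}{2},
\end{equation}
whose gradient graphs are among Joyce's examples in \cite{JoyceQuadrics}; see Li-Wei \cite{LiWei} for a sharp gradient estimate at small height in dimension three. Adding quadratic terms in further variables to (\ref{equ: FLW}) gives smooth non-quadratic solutions with $|u|\leq C(1+|x|^2)$ at every subcritical phase.

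The examples of \cite{BOS} and \cite{FLW} are saddle shaped on large scales: in some directions they tend to $-\infty$ quadratically. They therefore leave open whether convexity in Yuan's theorem can be replaced by the two-sided growth condition
\begin{equation}\label{equ: two-sided}
c\,(1+|x|^2)\leq u(x)\leq C\,(1+|x|^2),\qquad 0<c<C.
\end{equation}
Upper and lower bounds of this kind are the usual growth hypotheses in Liouville theorems for Hessian equations, cf. \cite{BCGJ,LRW}. We answer this question in the negative in every dimension $n\geq4$.

\textbf{Statement of main results.}
Write $x=(x',x_n)\in\R^{n-1}\times\R$. Our main construction is the following.

\begin{Th}\label{thm 1}
Let $n\geq4$, $|\Theta|<(n-2)\pi/2$ and $\mu\in\R$, and set
\[
a_\pm=\tan\Big(\frac{\Theta\pm\pi/2}{n-1}\Big).
\]
Then there is a real analytic solution $u=u(|x'|,x_n)$ of (\ref{equ: slag}) on $\R^n$ such that $2u-\mu x_n^2$ is periodic in $x_n$ and, for some constant $C$,
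\begin{equation}\label{equ: pinching}
a_-|x'|^2+\mu x_n^2-C\ \leq\ 2u(x)\ \leq\ a_+|x'|^2+\mu x_n^2+C.
\end{equation}
Moreover $2u(x',\pm1)/|x'|^2\to a_\pm$ as $|x'|\to\infty$. In particular, $u$ is not a polynomial.
\end{Th}

The functions (\ref{equ: FLW}) satisfy (\ref{equ: pinching}) with $n=3$ and $\mu=0$, and in that dimension $a_-$ is always negative. For $n\geq4$ there are subcritical phases with $a_->0$, and taking $\mu>0$ we obtain:

\begin{Th}\label{thm 2}
For every $n\geq4$ and every $\Theta\in(\pi/2,(n-2)\pi/2)$ there is a non-polynomial real analytic solution of (\ref{equ: slag}) on $\R^n$ which satisfies (\ref{equ: two-sided}).
\end{Th}

By the results recalled above there is no such solution when $\Theta\geq(n-2)\pi/2$. There is also none when $\Theta\leq0$, because $D^2u\geq cI$ at a minimum point of $u-c|x|^2/2$. We do not decide the remaining range $0<\Theta\leq\pi/2$, which contains the positive subcritical phases of dimension three.

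One can also ask how small the gap between the two bounds may be. Savin's small perturbation theorem \cite{Savin}, applied to $R^{-2}u(Rx)$, provides a constant $\ep(n,a)>0$ with the following property: an entire solution with phase $n\arctan a$ and $|u-a|x|^2/2|\leq\ep(n,a)(1+|x|^2)$ is quadratic. The examples built from (\ref{equ: FLW}) have a gap which does not shrink with $n$. In contrast, Theorem \ref{thm 1} shows that this constant cannot be independent of the dimension.

\begin{Th}\label{thm 3}
For each $a\in\R$ there is a constant $C_a$ such that, for all large $n$, equation (\ref{equ: slag}) with $\Theta=n\arctan a$ has a non-polynomial real analytic solution on $\R^n$ with
\[
\Big|u(x)-\frac a2|x|^2\Big|\leq\frac{C_a}{n}\,(1+|x|^2).
\]
\end{Th}

\textbf{Organisation of paper.}
In Section \ref{section: preliminaries} we reduce the rotationally symmetric problem to a scalar equation $s_{tt}+\Delta H(s)=0$ in divergence form, which has no singularity on the axis. Its radial solutions always give special Lagrangian immersions, and these are graphs when a first order inequality holds. In Section \ref{section: odd} we construct periodic solutions of large amplitude which are odd in $t$, and show that they are close to a triangular wave. These correspond to $\mu=0$. In Section \ref{section: mean} we perturb them so as to prescribe the mean of $H(s)$, and we prove the estimate needed for the graph condition. The three theorems are deduced in Section \ref{section: entire}.

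\section{Preliminaries}\label{section: preliminaries}

Throughout we fix $n\geq4$ and set
\[
p=n-1,\qquad q=\frac{p}{p-2}>1.
\]
We write $f\lesssim g$ if $f\leq Cg$ with $C$ depending only on $n$, and $f\approx g$ if $f\lesssim g\lesssim f$. Until the end of Section \ref{section: mean}, the letters $c,C,C_1,C_2,\dots$ denote positive constants depending only on $n$.

\textbf{The reduced equation.}
Since $p\geq3$, the odd increasing function
\[
G(h)=\int_0^h(1+\eta^2)^{\frac1p-1}\,d\eta
\]
has a finite limit $\ka$ at $+\infty$. Let $H:(-\ka,\ka)\to\R$ be its inverse. Then $H'=(1+H^2)^{1-1/p}\geq1$, and $H$ is convex on $[0,\ka)$. Put $\delta(s)=\ka-|s|$. As $\ka-G(h)\sim qh^{-1/q}$ for $h\to+\infty$, we have
\begin{equation}\label{equ: H}
(1+H^2)^{1/2}\approx\delta^{-q},\qquad H'\approx\delta^{-q-1},\qquad H^{(k)}=O(\delta^{-q-k})\ \text{ for each }k,
\end{equation}
and $\delta^{q+1}H'$ has a positive limit as $\delta\to0$. We shall study the equation
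\begin{equation}\label{equ: reduced}
s_{tt}+\Delta H(s)=0,\qquad (y,t)\in\R^{p+2}\times\R,
\end{equation}
for smooth functions with values in $(-\ka,\ka)$. Here and below $\Delta$ and $\nabla$ act on $y$ only. We always write $h=H(s)$ and $\rho=|y|$. For solutions which are radial in $y$ we also write $s=s(\rho,t)$ and
\begin{equation}\label{equ: E}
\vp=\frac{\arctan h}{p},\qquad E=\frac{\rho\,h_\rho}{\sqrt{1+h^2}}.
\end{equation}

\textbf{Rotationally symmetric special Lagrangians.}
An $\mathrm{O}(p)$-invariant Lagrangian in $\C^p\times\C$ is swept out by a surface in $\C^2$, with coordinates $(z,w)$ say; see Bryant \cite{Bryant} for the local theory near the axis $z=0$. We parametrise this surface by $\mathrm{Re}\,z^p$ and $\mathrm{Re}\,w$, in the manner of Joyce's treatment of the case $p=2$ in \cite{JoyceU1}.

\begin{Prop}\label{prop: reduction}
Let $|\Theta|<(n-2)\pi/2$ and $\gamma=\Theta/p$. Let $s$ be a radial solution of (\ref{equ: reduced}) on $\R^{p+2}\times\R$ such that $s(0,\cdot)$ has a zero and
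\begin{equation}\label{equ: graph condition}
\cos(\gamma+\vp)+\frac Ep\,\sin\big((p-1)\vp-\gamma\big)>0
\end{equation}
everywhere. Then for each $t$ the function $r=\rho\,(1+h^2)^{1/(2p)}\cos(\gamma+\vp)$ of $\rho$ is an increasing bijection of $[0,\infty)$. Moreover, there is a real analytic solution $u=u(r,t)$ of (\ref{equ: slag}) on $\R^n$, where $r=|x'|$ and $t=x_n$, such that
\begin{equation}\label{equ: derivatives of u}
u_r=r\tan(\gamma+\vp),\qquad u_{tt}(0,t)=-h(0,t).
\end{equation}
\end{Prop}

\begin{proof}
We restrict $s$ to $\R^p\times\R$, where it is again smooth and radial, and put $J=h+\rho h_\rho/p$. The smooth $1$-form $p^{-1}s_t\,\rho\,d\rho-J\,dt$ is closed, since
\[
\frac{\rho}{p}s_{tt}+J_\rho=\frac\rho p\Big(s_{tt}+h_{\rho\rho}+\frac{p+1}{\rho}h_\rho\Big)=0.
\]
Hence there is a smooth radial function $v$ on $\R^p\times\R$ with $v_\rho=\rho s_t/p$ and $v_t=-J$. Let $\zeta=(1+ih)^{1/p}=|\zeta|e^{i\vp}$ and define
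\[
F:\R^p\times\R\to\C^n,\qquad F(y,t)=\big(e^{i\gamma}\zeta\,y,\ t+iv\big).
\]
Set $z=\rho\zeta$ and $w=t+iv$. From $d\zeta/dh=i\zeta/(p(1+ih))$ we get $\mathrm{Im}(\bar\zeta\,d\zeta/dh)=G'(h)/p$. Thus the K\"ahler form pulls back to
\[
\mathrm{Im}(\bar z_\rho z_t+\bar w_\rho w_t)\,d\rho\w dt=\Big(\frac{\rho s_t}{p}-v_\rho\Big)d\rho\w dt=0.
\]
Next, $\zeta^{p-1}z_\rho=1+iJ$ and $\zeta^{p-1}z_t=i\rho h_t/p$. So the holomorphic volume form pulls back to $dy_1\w\cdots\w dy_p\w dt$ multiplied by
\begin{equation}\label{equ: volume form}
e^{i\Theta}\zeta^{p-1}(z_\rho w_t-z_tw_\rho)=e^{i\Theta}\Big(1+J^2+\frac{\rho^2}{p^2}H'(s)s_t^2\Big).
\end{equation}

The phase being subcritical means exactly that $|\gamma|+\pi/(2p)<\pi/2$. Since $|\vp|<\pi/(2p)$, the function $r=\mathrm{Re}(e^{i\gamma}z)$ is bounded below by a positive multiple of $\rho$. The formula for $d\zeta/dh$ shows that $r_\rho$ is $|\zeta|$ times the left hand side of (\ref{equ: graph condition}). It follows that $\mathrm{Re}\,F$ is an orientation preserving diffeomorphism of $\R^n$. The image of $F$ is therefore an entire Lagrangian graph $\{x+iDu(x)\}$. Reading off $\mathrm{Im}\,F$ shows that $u=u(r,t)$ and gives (\ref{equ: derivatives of u}).

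By (\ref{equ: volume form}), $e^{-i\Theta}\det(I+iD^2u)$ is positive. So $\sum\arctan\lambda_j$ is a constant congruent to $\Theta$ modulo $2\pi$. At a point of the axis where $h=0$ we have $D^2u=\mathrm{diag}(\tan\gamma,\dots,\tan\gamma,0)$, and hence the constant is $\Theta$. Finally, smooth solutions of the analytic elliptic equation (\ref{equ: slag}) are real analytic.
\end{proof}

\textbf{Elementary examples.}
Constant solutions of (\ref{equ: reduced}) lead to quadratic polynomials. The solution $s=\ka t$ leads to a function which is quadratic in $x'$, and its gradient graph is one of Joyce's examples obtained by evolving paraboloids \cite{JoyceQuadrics}. The same ansatz underlies Warren's solution \cite{Warren}. For $n\geq4$ this example lives only on the slab $|t|<1$, because $h\to\pm\infty$ as $t\to\pm1$. Repeated reflection in $t=\pm1$ extends $\ka t$ to a triangular wave of period $4$. The solutions we construct round off the corners of this wave.

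\textbf{Elliptic theory.}
Write $S^1=\R/4\Z$, and let $B_R\subset\R^{p+2}$ be the ball of radius $R$ about the origin. The next lemma is proved by Trudinger's test function argument, cf. \cite[Theorem 10.7]{GT}.

\begin{Lemma}\label{lemma: max}
Let $\Omega$ be a bounded open subset of $\R^{p+2}\times\R$ or of $\R^{p+2}\times S^1$, and let $b,f\in C^\infty(\overline\Omega)$ with $b\geq1$. If $f_{tt}+\Delta(bf)\leq0$ in $\Omega$ and $f\geq0$ on $\partial\Omega$, then $f\geq0$ in $\Omega$.
\end{Lemma}

\begin{proof}
Let $\psi=\max(-f,0)\in H^1_0(\Omega)$ and $\ep>0$. Testing the inequality with $\psi/(\psi+\ep)$ gives
\[
\int_\Omega\frac{|D\psi|^2}{(\psi+\ep)^2}\leq\int_\Omega|\nabla b|\,\frac{|D\psi|}{\psi+\ep},
\]
where $D=(\nabla,\partial_t)$. By the Cauchy-Schwarz and Poincar\'e inequalities, $\log(1+\psi/\ep)$ is bounded in $L^2(\Omega)$ as $\ep\to0$. Hence $\psi=0$.
\end{proof}

The lemma applies to the first derivatives of a solution of (\ref{equ: reduced}), with $b=H'(s)$. It also gives a comparison principle: if $s^+$ is a supersolution and $s^-$ is a subsolution, we take
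\begin{equation}\label{equ: b}
f=s^+-s^-,\qquad b=\int_0^1H'(s^-+\theta f)\,d\theta.
\end{equation}

By \emph{interior estimates} we shall mean the following consequence of the De Giorgi-Nash and Schauder theories \cite[Chapters 6 and 8]{GT}. Suppose that $s_{tt}+\Delta\tilde H(s)=0$, and that $s$ takes values in a compact interval on which $\tilde H'$ has a positive lower bound and each derivative of $\tilde H$ is bounded. Then the derivatives of $s$ on compact subsets are bounded in terms of these data.

We call a solution of (\ref{equ: reduced}) on $\overline B_R\times S^1$ or on $\R^{p+2}\times S^1$ \emph{admissible} if it is radial in $y$, even about $t=1$ (and hence about $t=-1$), and non-decreasing in $t\in[-1,1]$.

\begin{Lemma}\label{lemma: dirichlet}
Let $g:S^1\to(-\ka,\ka)$ be smooth, even about $t=1$ and non-decreasing on $[-1,1]$. Then (\ref{equ: reduced}) has a unique solution on $\overline B_R\times S^1$ with $s(R,t)=g(t)$. It is admissible and depends continuously on $g$.
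\end{Lemma}

\begin{proof}
Given a measurable function $f$ with $\min g\leq f\leq\max g$, solve the linear equation $s_{tt}+\mathrm{div}(H'(f)\nabla s)=0$ with boundary values $g$. By the weak maximum principle and the energy estimate, $f\mapsto s$ is a continuous compact self-map of a closed convex subset of $L^2$. It has a fixed point by Schauder's theorem, and this is smooth up to the boundary by \cite[Chapters 6 and 8]{GT}. The comparison principle gives uniqueness, and hence the symmetries. Uniqueness and the same estimates give continuous dependence. Finally, $s_t$ vanishes at $t=\pm1$ and equals $g'$ at $\rho=R$, so $s_t\geq0$ on $B_R\times(-1,1)$ by Lemma \ref{lemma: max}.
\end{proof}

For a radial function $f$ on $\R^{p+2}$ define the average
\[
\bar f(\rho)=\frac{2p+4}{p}\int_0^1\theta(1-\theta^p)f(\theta\rho)\,d\theta,
\]
in which the weight has total mass one. Integrating the radial Laplacian twice shows that
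\begin{equation}\label{equ: green}
\Delta K=f\quad\Longrightarrow\quad K(\rho)=K(0)+\frac{\rho^2}{2p+4}\,\bar f(\rho)
\end{equation}
for smooth radial $K$. We use this to keep solutions away from the singular value $\ka$.

\begin{Lemma}\label{lemma: admissible}
Let $s$ be an admissible solution.
\begin{enumerate}
\item The function $s(\rho,1)$ is non-decreasing, and the mean $\frac12\int_{-1}^1h(\rho,t)\,dt$ is independent of $\rho$.
\item Let $\rho>0$ and $M\geq1$. Suppose that $s\geq0$ on $\overline B_{2\rho}\times[0,1]$, and that $\int_0^1h\,dt\leq M$ on $\overline B_{2\rho}$. Then for every $\tau\in(0,1]$,
\[
\ka-s(\rho,1)\geq c\Big(\frac\tau M\Big)^{1/q}-C\,\frac{\tau M}{\rho^2}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Comparison with a constant gives $s\leq s(\rho,1)$ on $B_\rho\times S^1$. Since $s_t=0$ at $t=\pm1$, the mean is a smooth radial harmonic function, and so it is constant. This proves (1).

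For (2), consider
\begin{equation}\label{equ: K}
K_\tau=\int_{1-\tau}^1(t-1+\tau)\,h\,dt,\qquad\text{which satisfies}\qquad\Delta K_\tau=s(\cdot,1)-s(\cdot,1-\tau)\geq0
\end{equation}
by (\ref{equ: reduced}) and an integration by parts. On $\overline B_{2\rho}$ we have $0\leq K_\tau\leq\tau M$, and $h(\cdot,1-\tau)\leq M/\tau$ by monotonicity in $t$. Hence $\Delta K_\tau\geq s(\rho,1)-G(M/\tau)$ on $B_{2\rho}\setminus B_\rho$. Applying (\ref{equ: green}) at radius $2\rho$ gives
\[
s(\rho,1)-G(M/\tau)\leq C\tau M/\rho^2.
\]
The result follows since $\ka-G(M/\tau)\approx(\tau/M)^{1/q}$.
\end{proof}

\section{Odd solutions on $\R^{n+1}\times S^1$}\label{section: odd}

Our solutions depend on an amplitude parameter $A\geq1$. We set
\begin{equation}\label{equ: ell}
Z=A+\rho^2,\qquad \ell=Z^{-(p-2)/2},\qquad\text{so that}\qquad \ell^{1-q}=Z.
\end{equation}
The function $\ell$ will be the width of the rounded corners. It tends to zero uniformly as $A\to\infty$, and a direct computation on $\R^{p+2}$ gives
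\begin{equation}\label{equ: ell derivatives}
\Delta\ell\leq-2(p-2)\frac{\ell}{Z},\qquad|\nabla\ell|^2\leq(p-2)^2\frac{\ell^2}{Z}.
\end{equation}

\begin{Prop}\label{prop: odd existence}
For each $A\geq1$ there is an admissible solution $s_0$ on $\R^{p+2}\times S^1$ which is odd in $t$, satisfies $\partial_\rho s_0\geq0$ for $0\leq t\leq2$, and for which $h_0=H(s_0)$ satisfies
\begin{equation}\label{equ: mass}
\int_0^1h_0\,dt\approx Z.
\end{equation}
\end{Prop}

\begin{proof}
Fix $R$, and for $\beta\in[0,\ka)$ let $s$ be the solution from Lemma \ref{lemma: dirichlet} with $g=\beta\sin(\pi t/2)$. By uniqueness it is odd in $t$. So it vanishes at $t=0,2$ and is non-negative in between. On $B_R\times(0,2)$ the function $g(t)$ is a supersolution. Therefore $s\leq g$ there, which gives $s_\rho\geq0$ at $\rho=R$. Applying Lemma \ref{lemma: max} to $\partial s/\partial y_1$ on $(B_R\cap\{y_1>0\})\times(0,2)$, we find that $s_\rho\geq0$ for $0\leq t\leq2$.

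Let $N=K_1=\int_0^1th\,dt$. By (\ref{equ: K}) we have $\Delta N=s(\cdot,1)$, and so (\ref{equ: green}) gives
\begin{equation}\label{equ: N}
N(0)+\frac{s(0,1)}{2p+4}\,\rho^2\leq N(\rho)\leq N(0)+\frac{\ka}{2p+4}\,\rho^2.
\end{equation}
When $\beta=0$ we have $N=0$. As $\beta\to\ka$, we have $N(R)=\int_0^1tH(g)\,dt\to\infty$ by (\ref{equ: H}), and hence $N(0)\to\infty$. We may thus choose $\beta$ so that $N(0)=A$. Then $s(0,1)\geq G(1)$, so $N\approx Z$ by (\ref{equ: N}). Since $h$ is non-negative and non-decreasing on $[0,1]$, we also have $N\leq\int_0^1h\,dt\leq2N$. Thus (\ref{equ: mass}) holds on $B_R$, uniformly in $R$.

Now let $R\to\infty$. As $1/q<1$, the lower bound in Lemma \ref{lemma: admissible} (2) is positive for small $\tau$. Hence on each fixed compact set $|s|$ stays away from $\ka$. By the interior estimates a subsequence converges smoothly on compact sets, and its limit $s_0$ has the stated properties.
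\end{proof}

\begin{Prop}\label{prop: odd asymptotics}
The solution $s_0$ satisfies $\ka t-C\ell\leq s_0\leq\ka t$ for $0\leq t\leq1$. In particular,
\begin{equation}\label{equ: s0 close}
|s_0-\ka t|\leq C\ell\qquad\text{for }|t|\leq1.
\end{equation}
\end{Prop}

\begin{proof}
For $t\in[0,1]$ let $s_\infty(t)$ be the increasing limit of $s_0(\rho,t)$ as $\rho\to\infty$. It is also the limit of the averages $\bar s_0(\rho,t)$. We first show that $s_\infty=\ka t$. By (\ref{equ: reduced}) and (\ref{equ: green}),
\begin{equation}\label{equ: averaged}
\partial_t^2\bar s_0(\rho,t)=-(2p+4)\,\frac{h_0(\rho,t)-h_0(0,t)}{\rho^2}\leq0,
\end{equation}
so $s_\infty$ is concave. We have $s_\infty(0)=0$, and $s_\infty(1)=\ka$ by (\ref{equ: mass}). Hence $s_\infty\geq\ka t$.

Suppose that $s_\infty(1-\tau)=\ka$ for some $\tau\in(0,1)$. Then $\Delta K_\tau\to0$ at infinity, so $K_\tau=o(\rho^2)$ by (\ref{equ: green}). On the other hand, monotonicity in $t$ gives $K_\tau\geq\frac12\tau^2\int_0^1h_0\,dt$, which contradicts (\ref{equ: mass}). Thus $h_0$ is bounded on $\{0\leq t\leq1-\tau\}$ for every $\tau\in(0,1)$, and (\ref{equ: averaged}) shows that $s_\infty$ is linear on $[0,1)$. As $\ka t\leq s_\infty\leq\ka$, we conclude that $s_\infty=\ka t$. This proves the upper bound. By Dini's theorem the convergence is uniform in $t$.

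The upper bound and (\ref{equ: H}) give $h_0\lesssim(1-t)^{-q}$. For any $\Lambda>0$ we split the integral in (\ref{equ: mass}) at $1-t=\Lambda\ell$ and use (\ref{equ: ell}) to obtain
\[
cZ\leq\Lambda\ell\,h_0(\rho,1)+C\Lambda^{1-q}Z.
\]
Taking $\Lambda$ large, depending only on $n$, we get $h_0(\rho,1)\gtrsim Z/\ell=\ell^{-q}$. That is, $s_0(\rho,1)\geq\ka-C_1\ell$ for some $C_1$.

Finally let $\ep>0$ and $S=\ka t-C_1\ell-\ep$. On $\{S>0,\ t<1\}$ the function $S$ is a subsolution, because $\Delta\ell\leq0$ and $H$ is convex on $[0,\ka)$. We have $S\leq s_0$ where $S=0$ and where $t=1$. By the uniform convergence above, the same holds at $\rho=R$ for all large $R$. The comparison principle gives $S\leq s_0$, and we let $\ep\to0$.
\end{proof}

\section{Solutions with prescribed mean on $\R^{n+1}\times S^1$}\label{section: mean}

By (\ref{equ: derivatives of u}), the growth of $u$ along the axis is determined by the mean of $h$, which vanishes for $s_0$. We now change this mean by a fixed amount. Oddness and monotonicity in $\rho$ are lost in the process, but for large $A$ the new solution stays close to the old one.

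\begin{Prop}\label{prop: mean}
Let $m\geq0$, and let $A$ be sufficiently large depending on $n$ and $m$. Then there is an admissible solution $s$ on $\R^{p+2}\times S^1$ such that
\begin{equation}\label{equ: L1}
s\geq s_0,\qquad\int_{-1}^1(h-h_0)\,dt=2m\quad\text{for all }\rho.
\end{equation}
Moreover, for $|t|\leq1$,
\begin{equation}\label{equ: two bounds}
|s-\ka t|\lesssim\ell,\qquad\delta(s)\approx1-|t|+\ell,
\end{equation}
and (\ref{equ: two bounds}) also holds for $s_0$.
\end{Prop}

\begin{proof}
Fix $R$. The integral $\int_{-1}^1H(s_0(R,t)+\beta)\,dt$ vanishes at $\beta=0$. It tends to $+\infty$ as $\beta$ increases to $\ka-s_0(R,1)$, because $s_0(R,\cdot)$ is Lipschitz and $q>1$. Choose $\beta$ so that it equals $2m$, and note that $0\leq\beta\lesssim\ell(R)$ by (\ref{equ: s0 close}). Let $s$ be the solution on $\overline B_R\times S^1$ with boundary values $s_0(R,t)+\beta$. By the comparison principle and Lemma \ref{lemma: admissible} (1), it satisfies (\ref{equ: L1}) for $\rho\leq R$. We estimate it independently of $R$.

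First we show that $|s-\ka t|\lesssim\ell$. The lower bound follows from $s\geq s_0$ and (\ref{equ: s0 close}). For the upper bound, (\ref{equ: L1}) and monotonicity in $t$ give
\begin{equation}\label{equ: shift}
h(\rho,t)\leq\frac1\ell\int_t^{t+\ell}h(\rho,t')\,dt'\leq h_0(\rho,t+\ell)+\frac{2m}{\ell}\qquad\text{for }-1\leq t\leq1-\ell.
\end{equation}
By (\ref{equ: s0 close}) we can fix $C_2\geq\ka$ such that $s_0(\rho,t+\ell)\leq\ka t+(C_2-1)\ell$ in this range, and such that
\[
S:=\ka t+C_2\ell
\]
satisfies $s\leq S$ at $\rho=R$. For a constant $C_3$ to be chosen, define $\Lambda\geq1$ by $\ka\Lambda=C_2(1+C_3)$, and let
\[
\Omega=\{\rho<R,\ -1<t<1-\Lambda\ell\}.
\]
On $\Omega$ we have $\ka-S\geq C_2C_3\ell$. We also have $H''(S)/H'(S)\leq C/(\ka-S)$, by (\ref{equ: H}) when $S\geq0$ and by concavity when $S\leq0$. Hence (\ref{equ: ell derivatives}) gives
\[
S_{tt}+\Delta H(S)=C_2H'(S)\Big(\Delta\ell+C_2\frac{H''(S)}{H'(S)}|\nabla\ell|^2\Big)\leq C_2H'(S)\,\frac{\ell}{Z}\Big(-2(p-2)+\frac{C}{C_3}\Big).
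\]
We fix $C_3$ so that this is negative, and take $A$ so large that $\Lambda\ell<1$.

At $t=-1$ and at $t=1-\Lambda\ell$ we have $\delta\lesssim\ell$ throughout the interval $[S-\ell,S]$. Thus
\[
H(S)-H(S-\ell)\geq c\,\ell^{-q}\geq\frac{2m}{\ell}
\]
once $A$ is large. By (\ref{equ: shift}) it follows that $s\leq S$ at these points. So $s\leq S$ on $\partial\Omega$, and by comparison on $\Omega$. In the remaining region $t\geq1-\Lambda\ell$ we simply have $s<\ka\leq\ka t+\ka\Lambda\ell$. This proves the first estimate in (\ref{equ: two bounds}).

Next we show that $\delta(s)\gtrsim\ell$ for $\rho\leq R/2$, assuming $R\geq2\sqrt A$ and $A\geq m$. If $\sqrt A\leq\rho\leq R/2$, then by (\ref{equ: mass}) and (\ref{equ: L1}) we can apply Lemma \ref{lemma: admissible} (2) with $M=CZ$ and $\tau=\eta\ell$, where $0<\eta\leq1$. Since $\ell/Z=\ell^q$ and $Z\leq2\rho^2$, we get
\[
\ka-s(\rho,1)\geq(c\,\eta^{1/q}-C\eta)\,\ell.
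\]
For a small $\eta$ depending only on $n$, this gives $\ka-s(\rho,1)\gtrsim\ell$. The same bound follows for $\rho\leq\sqrt A$ by Lemma \ref{lemma: admissible} (1), as $\ell(\rho)\approx\ell(\sqrt A)$ there. Since
\[
-s(\rho,1)\leq-s_0(\rho,1)\leq s_0\leq s\leq s(\rho,1),
\]
both $\delta(s)$ and $\delta(s_0)$ are at least $c\ell$.

The first estimate in (\ref{equ: two bounds}) implies $|\delta(s)-\ka(1-|t|)|\lesssim\ell$. Combined with $\delta(s)\gtrsim\ell$ this yields the second, and the same reasoning applies to $s_0$. By the interior estimates we can now let $R\to\infty$ along a subsequence.
\end{proof}

It remains to control the quantity $E$ defined in (\ref{equ: E}). Away from the corners we show that it is small. Near the corners we show only that it almost has the sign of $h$.

\begin{Th}\label{thm: estimate}
Let $m\in\R$, $h_1>0$ and $\ep>0$. Then there is an admissible solution $s$ on $\R^{p+2}\times S^1$ such that:
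\begin{enumerate}
\item $h$ has mean $m$, the function $h(0,\cdot)$ changes sign, and $h(\rho,\pm1)\to\pm\infty$ as $\rho\to\infty$;
\item $|E|\leq\ep$ wherever $|h|\leq h_1$;
\item $\mathrm{sign}(h)\,E\geq-\ep$ everywhere.
\end{enumerate}
\end{Th}

\begin{proof}
Replacing $s$ by $-s(y,-t)$ if necessary, we may assume that $m\geq0$. We claim that the solution of Proposition \ref{prop: mean} works for large $A$. Property (1) follows from (\ref{equ: L1}) and (\ref{equ: two bounds}).

Suppose that (2) or (3) fails for a sequence of these solutions with $A_j\to\infty$, at points $(y_j,t_j)$. By symmetry we can take $|t_j|\leq1$. Let $Z_j,\ell_j,E_j$ be the values of $Z,\ell,E$ at these points, and put $\tau_j=1-|t_j|$. Note that $\ell_j\to0$. We pass to subsequences without comment, and distinguish two cases.

\emph{Case 1: $\tau_j/\ell_j$ is bounded.} Then $t_j\to\sigma\in\{1,-1\}$, and $\sigma h(y_j,t_j)\to+\infty$ by (\ref{equ: two bounds}). So it is (3) that fails, that is, $\sigma E_j<-\ep$. Introduce variables $(\hat y,\hat t)$ and functions $\hat\delta,\hat h$ by
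\[
y=\sqrt{Z_j}\,\hat y,\qquad t=\sigma+\ell_j\hat t,\qquad\hat\delta=\delta(s)/\ell_j,\qquad\hat h=\sigma\ell_j^q\,h,
\]
and define $\hat h_0$ from $h_0$ in the same way. Let $\alpha=\lim A_j/Z_j$ and $U=\{\hat y:\alpha+|\hat y|^2>0\}$. The rescaled points $(\hat y_j,\hat t_j)$ converge to a point of $U\times\R$ with $\alpha+|\hat y|^2=1$.

On any compact subset of $U\times\R$ and for large $j$, the estimates (\ref{equ: two bounds}) show that $\sigma s>0$ and that $\hat\delta$ lies between two positive constants. Since $\ell_j/Z_j=\ell_j^q$, equation (\ref{equ: reduced}) becomes
\[
\hat\delta_{\hat t\hat t}+\Delta_{\hat y}\big(-\ell_j^qH(\ka-\ell_j\hat\delta)\big)=0.
\]
By (\ref{equ: H}) the interior estimates apply uniformly in $j$. Hence $\hat h$ is locally bounded in $C^2$ and locally bounded away from zero, and so is $\hat h_0$. By (\ref{equ: L1}), the integral of $|\hat h-\hat h_0|$ over a period in $\hat t$ equals $4m\ell_j^{q-1}$, which tends to zero. Therefore $\hat h-\hat h_0\to0$ in $C^1_{\mathrm{loc}}(U\times\R)$. Proposition \ref{prop: odd existence} and oddness give $\hat y\cdot\nabla_{\hat y}\hat h_0\geq0$ at $(\hat y_j,\hat t_j)$. It follows that
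\[
\liminf_{j\to\infty}\sigma E_j=\liminf_{j\to\infty}\frac{\hat y\cdot\nabla_{\hat y}\hat h}{(\ell_j^{2q}+\hat h^2)^{1/2}}(\hat y_j,\hat t_j)\geq0,
\]
which is a contradiction.

\emph{Case 2: $\tau_j/\ell_j\to\infty$.} We show that $E_j\to0$, which is incompatible with the failure of either (2) or (3). Let
\[
f=\frac{s-\ka t}{\ell_j},\qquad R_j=\tau_j^{-1/(p-2)},\qquad y=y_j+R_j\hat y.
\]
Since $\ka t$ solves (\ref{equ: reduced}) on $|t|<1$, we have $f_{tt}+\Delta(bf)=0$ there, with $b$ the average of $H'$ between $\ka t$ and $s$, as in (\ref{equ: b}). The function $\sqrt Z$ is $1$-Lipschitz in $y$, and
\[
R_j/\sqrt{Z_j}=(\ell_j/\tau_j)^{1/(p-2)}\to0.
\]
So $\ell/\ell_j\to1$ locally uniformly in $\hat y$. By (\ref{equ: two bounds}), on each bounded set of $\hat y$ we then have $|f|\leq C$ for large $j$. Furthermore, (\ref{equ: H}) and (\ref{equ: two bounds}) give
\[
|E_j|\lesssim\frac{\sqrt{Z_j}\,|\nabla s|}{\tau_j}=\Big(\frac{\ell_j}{\tau_j}\Big)^{\frac{p-3}{p-2}}|\nabla_{\hat y}f|,
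\]
with the gradients evaluated at $(y_j,t_j)$. As $p\geq3$, it suffices to prove that $\nabla_{\hat y}f\to0$ at these points.

Assume first that $\tau_j\to0$, so that $t_j\to\sigma\in\{1,-1\}$, and write $1-\sigma t=\tau_j\hat\tau$. Then $\delta(s)/\tau_j\to\ka\hat\tau$ locally uniformly on $\{\hat\tau>0\}$. Since $\tau_j^2R_j^{-2}=\tau_j^{q+1}$, the interior estimates apply as in Case 1 and the convergence is smooth. Hence $\tau_j^{q+1}b$ converges smoothly to $b_0\hat\tau^{-q-1}$ for a constant $b_0>0$. By the Schauder estimates, $f$ converges smoothly on compact sets to a bounded solution of
\[
\partial_{\hat\tau}^2f_\infty+b_0\hat\tau^{-q-1}\Delta_{\hat y}f_\infty=0\qquad\text{on }\R^{p+2}\times(0,\infty).
\]
In the variable $\xi=\hat\tau^{-1/(p-2)}$ this reads
\[
\partial_\xi^2f_\infty+\frac{p-1}{\xi}\,\partial_\xi f_\infty+(p-2)^2b_0\,\Delta_{\hat y}f_\infty=0.
\]
After a dilation of $\hat y$, we may thus view $f_\infty$ as a bounded harmonic function on $\R^{p+2}\times(\R^p\setminus\{0\})$. The omitted subspace has codimension $p\geq3$ and is removable. So $f_\infty$ is constant by Liouville's theorem, as required.

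Assume finally that $\tau_j$ has a positive limit, and let $R_\infty=\lim R_j$. We keep the variable $t$. In the same way, $f$ converges smoothly on compact sets to a bounded solution of
\begin{equation}\label{equ: slab}
\partial_t^2f_\infty+R_\infty^{-2}H'(\ka t)\,\Delta_{\hat y}f_\infty=0\qquad\text{on }\R^{p+2}\times(-1,1).
\end{equation}
We apply the gradient estimate for (\ref{equ: slab}) on boxes of size $(1-|t|)/2$ in $t$ and $(1-|t|)^{-1/(p-2)}$ in $\hat y$. By (\ref{equ: H}) this gives $|\nabla_{\hat y}f_\infty|=O\big((1-|t|)^{1/(p-2)}\big)$, uniformly in $\hat y$. So each component of $\nabla_{\hat y}f_\infty$ is a bounded solution of (\ref{equ: slab}) which tends to zero uniformly as $t\to\pm1$. On a slab $|t|\leq t_1<1$ the maximum principle holds for bounded solutions, because $|\hat y|^2+L(1-t^2)$ is a supersolution there for large $L$. Letting $t_1\to1$ gives $\nabla_{\hat y}f_\infty=0$, and this concludes the proof.
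\end{proof}

\section{Entire solutions of the special Lagrangian equation on $\R^n$}\label{section: entire}

We now combine Theorem \ref{thm: estimate} with Proposition \ref{prop: reduction}.

\begin{proof}[Proof of Theorem \ref{thm 1}]
Let $\gamma=\Theta/p$. The phase is subcritical, so $|\gamma|<(p-1)\pi/(2p)$ and
\[
\ep:=\cos\Big(|\gamma|+\frac{\pi}{2p}\Big)>0.
\]
For the same reason we can choose $h_1>0$ such that $(p-1)|\vp|\geq|\gamma|$ whenever $|h|\geq h_1$. Let $s$ be given by Theorem \ref{thm: estimate} for these values and for $m=-\mu$.

We have $\cos(\gamma+\vp)\geq\ep$ everywhere. Where $|h|\leq h_1$, the second term in (\ref{equ: graph condition}) is at least $-\ep/p$ by property (2). Where $|h|\geq h_1$, the angle $\mathrm{sign}(h)((p-1)\vp-\gamma)$ lies in $[0,\pi)$, so the same lower bound holds by property (3). Thus (\ref{equ: graph condition}) is satisfied, and Proposition \ref{prop: reduction} gives an entire solution $u(r,t)$.

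By (\ref{equ: derivatives of u}), the function $u_{tt}(0,t)$ has period $4$ and mean $\mu$. After subtracting a multiple of $t$ from $u$, which does not affect (\ref{equ: slag}) or (\ref{equ: derivatives of u}), the function $2u(0,t)-\mu t^2$ is therefore periodic. The relation between $r$ and $\rho$ is periodic in $t$, so $u_r$ is periodic too, and hence so is $2u-\mu t^2$. Since $|\vp|<\pi/(2p)$, we have
\[
a_-r\leq u_r\leq a_+r,
\]
and integrating in $r$ gives (\ref{equ: pinching}). By property (1), $\vp(\rho,\pm1)\to\pm\pi/(2p)$ as $\rho\to\infty$. So $u_r(r,\pm1)/r\to a_\pm$, which gives the stated limits. As $a_+\neq a_-$, the periodic function $2u-\mu t^2$ is not independent of $t$, and so it is not a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 2}]
If $\pi/2<\Theta<(n-2)\pi/2$ then $a_->0$. Take $\mu=1$ in Theorem \ref{thm 1} and add a large constant to $u$.
\end{proof}

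\begin{proof}[Proof of Theorem \ref{thm 3}]
Let $\theta=\arctan a$. The phase $n\theta$ is subcritical for large $n$, and
\[
a_\pm=\tan\Big(\theta+\frac{\theta\pm\pi/2}{n-1}\Big)=a+O(1/n).
\]
Take $\mu=a$ in Theorem \ref{thm 1}. The rescaled solution $R^{-2}u(Rx)$ satisfies (\ref{equ: pinching}) with $C/R^2$ in place of $C$, and it suffices to take $R$ large.
\end{proof}

\begin{Rem}\
\begin{enumerate}
\item At the endpoint $\Theta=\pi/2$ we have $a_-=0$. Theorem \ref{thm 1} then still gives, for every $n\geq4$, a non-polynomial entire solution with $0\leq u\leq C(1+|x|^2)$.
\item Theorem \ref{thm 2} carries over to the deformed Hermitian Yang-Mills equation \cite{LYZ} on flat $\C^n$. Let $u$ be as in that theorem, with $c$ as in (\ref{equ: two-sided}), and set
\[
\psi(z)=2u(\mathrm{Re}\,z)-c\,\mathrm{Re}(z_1^2+\cdots+z_n^2).
\]
The eigenvalues of $i\partial\bar\partial\psi$ with respect to $\frac i2\sum dz_j\w d\bar z_j$ are those of $D^2u$. So $i\partial\bar\partial\psi$ is a non-constant solution with phase $\Theta$, and its potential $\psi$ lies between two positive multiples of $1+|z|^2$.
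\end{enumerate}
\end{Rem}

\end{document}
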